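# Hadamard well-posedness in $H^3$ for the free boundary Euler equations of a compressible liquid with variable entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional non-isentropic compressible Euler equations for a liquid in vacuum are locally well posed, under the Taylor sign condition, when the pressure, velocity, entropy and free surface all lie in $H^3$. No derivatives are lost, and the solution depends continuously on the data in $H^3$. At this regularity the material derivative of the Taylor coefficient is not controlled in $L^\infty$, so the usual energy estimate fails. We replace it by a boundary estimate for sound waves and a frequency-dependent correction of the surface energy.

## 1. Introduction

Let $U=(p,v,S)$ denote pressure, velocity and entropy, and let $D_t=\partial_t+v\cdot\nabla$. We study

$$
\rho D_tv+\nabla p=\rho G,\qquad \kappa D_tp+\operatorname{div}v=0,\qquad D_tS=0\quad\text{in }\Omega_t,\qquad p=0\quad\text{on }\Gamma_t=\partial\Omega_t. \tag{1.1}
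$$

The domain $\Omega_t$ moves with the flow of $v$, and $G\in\mathbb R^3$ is constant. The density $\rho(p,S)$ is smooth, with $\rho>0$ and $\rho_p>0$, and $\kappa=\rho_p/\rho$. We assume this on all of $\mathbb R^2$. An equation of state given near a compact rectangle can be extended in this way, by extending $\kappa$ and integrating in $p$. Solutions are classical, that is, $C^1$ up to the boundary.

The *Taylor sign condition* is $-\partial_np>0$ on the boundary, where $n$ is the outward normal. The equations express $D_t^jp$ through spatial derivatives of $U$. Data in $H^k$ are *compatible* if these expressions vanish on $\Gamma_0$ for $0\le j\le k-1$. For $k=3$ this means

$$
p=0,\qquad \operatorname{div}v=0,\qquad \operatorname{div}(\rho^{-1}\nabla p)+\operatorname{tr}\big((\nabla v)^2\big)=0\qquad\text{on }\Gamma_0 .
$$

### Previous results

Lindblad [Li] proved local existence for isentropic liquids by Nash–Moser iteration. Trakhinin [Tr, Theorem 2.1] treated variable entropy. He obtained $H^m$ solutions from $H^{m+7}$ data for $m\ge6$, so the data need at least 13 derivatives. The extension to magnetohydrodynamics in [TW] also loses derivatives. For barotropic liquids, constructions without Nash–Moser iteration were given in [CHS, GLL, LuZ], at regularity above $H^3$. For variable entropy, Luo, Trivisa and Zeng obtained a priori estimates without loss; see the account in [LZ].

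The lowest regularity known to me is that of T. Luo and R. Zhang [LZ]. They prove Hadamard well-posedness for bounded barotropic liquids in the class

$$
\Gamma\in H^s,\qquad v\in H^s,\qquad \text{enthalpy}\in H^{s+1/2},\qquad \operatorname{div}v\in H^{s-1/2},\qquad s>3 .
$$

The extra half derivative is used to bound $D_t\partial_np$ pointwise.

### New results

We say that $(\Omega^n,U^n)\to(\Omega,U)$ *in $H^3$* if the boundaries converge in $H^3$ as local graphs, and $U^n,U$ have extensions to the whole space that converge in $H^3$.

We first take $G=0$ and $\Omega_t=\{(x,z)\in\mathbb T^2\times\mathbb R:\ z<\varphi(t,x)\}$. Put

$$
\mathcal N_k=1+\|U\|_{H^k(\Omega_t)}+\|\varphi\|_{H^k(\mathbb T^2)},\qquad A(t,x)=-\partial_zp(t,x,\varphi(t,x)).
$$

**Theorem 1.** For every $M_0$ there is $T>0$ such that the following holds for all compatible $H^3$ data with $\mathcal N_3(0)\le M_0$ and $A(0)\ge1/M_0$.

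1. Problem (1.1) has a solution on $[0,T]$ that is continuous in time in $H^3$. It satisfies $A\ge 1/(4M_0)$ and $A\in H^2((0,T)\times\mathbb T^2)$.
2. It is the only solution with $\sup_t\mathcal N_3<\infty$.
3. If a sequence of such data converges in $H^3$, the solutions converge in $H^3$, uniformly on $[0,T]$.
4. If the data are compatible $H^k$ data for an integer $k\ge4$, then $\sup_{[0,T]}\mathcal N_k<\infty$.

For general domains in $\mathbb R^3$, call $(\Omega,U)$ *uniformly $H^k$*, with constants $r,K$, if two conditions hold:

- $\|U\|_{H^k(\Omega\cap B)}\le K$ for every unit ball $B$.
- In the ball of radius $r$ about each boundary point, $\Omega$ is the subgraph, over the tangent plane, of a function with $H^k(\mathbb R^2)$ norm at most $K$.

This includes all $H^k$ data on bounded domains with $H^k$ boundary.

**Theorem 2.** Let $G\in\mathbb R^3$ and let $k\ge3$ be an integer. Suppose the data are uniformly $H^k$, compatible, and satisfy $-\partial_np\ge1/K$. Then there is $T=T(k,r,K)>0$ such that (1.1) has a unique solution that is uniformly $H^k$ on $[0,T]$, with constants independent of $t$. For bounded domains, the solution is continuous in time and depends continuously on the data, both in $H^3$.

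Compared with [Tr], 13 derivatives become 3 and the loss of 7 derivatives disappears. Compared with [LZ], the pressure requirement drops from $H^{7/2+}$ to $H^3$, the velocity and surface reach the endpoint $H^3$, and the entropy may vary. The exponent 3 is the least integer allowed by the classical theory of symmetric hyperbolic systems without boundary [Ka].

Fractional exponents and the relativistic equations are not treated here. In [Tr] the pressure grows without bound with depth. The proof of Theorem 2 is local, so for such data it gives a solution on every layer of finite depth, for a time that may depend on the layer.

### Method

The standard energy contains $\int A\,|\partial^3\varphi|^2$, and its derivative involves $D_tA$. The trace theorem gives only $D_tA\in H^{1/2}(\mathbb T^2)$. A Rellich multiplier, as in the hidden regularity theory of [LLT], gains half a derivative and gives $A\in H^2_{t,x}$. This still does not bound $D_tA$ pointwise.

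However, a surface wave of frequency $\lambda$ oscillates in time at frequency $\lambda^{1/2}$. We smooth the Taylor coefficient at that scale and correct the energy as Tarama [Ta] did for wave equations with Zygmund coefficients (see also [CDFM]). The $H^2_{t,x}$ bound is exactly what this correction needs.

## 2. Preliminaries

Until Section 8 we work in the setting of Theorem 1. "Smooth" means $H^\infty$.

### Notation

We write $\|\cdot\|_s$ and $|\cdot|_s$ for the norms of $H^s(\Omega_t)$ and $H^s(\mathbb T^2)$. The inner products of $H^1(\Omega_t)$ and $L^2(\mathbb T^2)$ are $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$. Traces $f|_\Gamma$ are regarded as functions on $\mathbb T^2$. Subscripts on $\varphi$ denote derivatives. The Littlewood–Paley projections on $\mathbb T^2$ are $\Delta_\lambda$, $\lambda=1,2,4,\dots$. Set

$$
N=(-\nabla\varphi,1),\quad \tau_i=(e_i,\varphi_i),\quad V=(v_1,v_2)|_\Gamma,\quad \mathcal D=\partial_t+V\cdot\nabla_x,\quad a=A/\rho|_\Gamma,\quad \omega=\operatorname{curl}v .
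$$

Then $(D_tf)|_\Gamma=\mathcal D(f|_\Gamma)$, and

$$
\partial_t\varphi=N\cdot v|_\Gamma,\qquad \mathcal D\varphi_i=N\cdot\partial_i(v|_\Gamma),\qquad \mathcal D(v|_\Gamma)=aN,\qquad \mathcal D(\rho|_\Gamma)=0 .
$$

On $\mathbb T^2$ we use that $H^{1/2}\subset L^4$, that $H^1\cdot H^1\subset H^{3/4}$, and that functions in $H^1\cap L^\infty$ multiply $H^{1/2}$.

### Counting derivatives

Let $\mathcal P_j$ denote any finite sum of terms $c(U)\,\partial^{\alpha_1}U\cdots\partial^{\alpha_q}U$. Here $c$ is smooth, the derivatives are spatial, $|\alpha_i|\ge1$ and $\sum|\alpha_i|=j$. We write $\mathcal R_j$ if every term has $q\ge2$.

We have $D_tU=\mathcal P_1$ and $[D_t,\partial]=-\partial v\cdot\nabla$. Hence $D_t$ and $\nabla$ both map $\mathcal P_j$ to $\mathcal P_{j+1}$ and $\mathcal R_j$ to $\mathcal R_{j+1}$. The Gagliardo–Nirenberg inequalities give

$$
\|\mathcal P_j\|_0+\|\mathcal R_{j+1}\|_0\le C(\mathcal N_3)\,\|U\|_j . \tag{2.1}
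$$

With $\Box=\rho_pD_t^2-\Delta$, the equations imply

$$
\Box p=\mathcal R_2,\qquad D_t\nabla^{j-1}\omega=\mathcal R_{j+1},\qquad D_t\nabla^jS=\mathcal R_{j+1}. \tag{2.2}
$$

If $w$ is obtained from $p$ by applying two of the operators $D_t,\partial$, then $\Box w=\mathcal R_4$.

### Flattening

Let $\mathcal O=\mathbb T^2\times(-\infty,0)$ and $\Theta(x,y)=(x,\,y+e^{\nu y\langle D_x\rangle}\varphi)$. For small $\nu>0$, depending on a bound for $|\varphi|_{5/2}$, this is a diffeomorphism from $\mathcal O$ to $\Omega$. If $\varphi\in H^s$, then $\Theta-\mathrm{id}\in H^{s+1/2}$. Convergence in $H^3$ is equivalent to convergence of $(U\circ\Theta,\varphi)$ in $H^3(\mathcal O)\times H^3(\mathbb T^2)$, by continuity of composition and inversion [IKT].

The pulled-back Laplacian has divergence-form coefficients in $\mathrm{const}+H^2(\mathcal O)$. The usual trace theorem and difference quotient argument therefore give, for $j=1,2,3$,

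$$
\big|f|_\Gamma\big|_{j-1/2}\lesssim\|f\|_j\lesssim\|(1-\Delta)f\|_{j-2}+\big|f|_\Gamma\big|_{j-1/2}. \tag{2.3}
$$

The constants depend only on $|\varphi|_{5/2}$.

### The Dirichlet-to-Neumann operator

Let $\mathcal Hg$ solve $(1-\Delta)\mathcal Hg=0$ with trace $g$, and let $\mathcal H^*$ be the $L^2$ adjoint of $\mathcal H$. Define $\Lambda$ by $(\Lambda f,g)=\langle F,\mathcal Hg\rangle$, where $F$ is any $H^1$ extension of $f$. Put $\mathcal K=D_t\mathcal H-\mathcal H\mathcal D$. The transport formula gives

$$
\frac d{dt}\langle f,\theta\rangle=\langle D_tf,\theta\rangle+\langle f,D_t\theta\rangle+\beta(f,\theta),\qquad \beta(f,\theta)=\int_{\Omega_t}\mathcal B\nabla f\cdot\nabla\theta+f\theta\operatorname{div}v, \tag{2.4}
$$

where $\mathcal B=(\operatorname{div}v)I-\nabla v-\nabla v^T$.

**Lemma 3.** The following hold for a smooth solution. The constants in (a) and (b) depend only on $|\varphi|_{5/2}$, and those in (c) and (d) only on $\mathcal N_3$.

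(a) $\|\mathcal Hg\|_{s+1/2}\lesssim|g|_s$ for $s=-\frac12,\frac12,\frac32$. Also $\|\mathcal Hg\|_{L^3}\lesssim|g|_0$ and $(\Lambda g,g)\approx|g|_{1/2}^2$.

(b) $|[\Lambda,b]f|_0\lesssim|b|_{3/2}|f|_{1/2}$.

(c) $|[\Delta_\lambda,\Lambda]f|_{-1/2}\lesssim\lambda^{-3/4}|f|_{1/2}$.

(d) $\|\mathcal Kg\|_0\lesssim|g|_0$, and $\big|\frac d{dt}(\Lambda g,g)-2(\Lambda g,\mathcal Dg)\big|\lesssim|g|_{1/2}^2$.

*Proof.* (a) The cases $s>0$ and the equivalence follow from (2.3). For $F\in L^2$, let $w$ solve $(1-\Delta)w=F$ with $w|_\Gamma=0$. Then $\mathcal H^*F=-N\cdot\nabla w|_\Gamma\in H^{1/2}$, which gives $s=-\frac12$ by duality. Interpolating between $H^{-1/2}\to L^2$ and $H^{1/2}\to L^6$ gives the $L^3$ bound.

(b) Let $B,F,\theta$ be the $\mathcal H$-extensions of $b,f,g$. Then

$$
([\Lambda,b]f,g)=\int_\Omega\nabla B\cdot(F\nabla\theta-\theta\nabla F)=\int_{\mathbb T^2}(N\cdot\nabla B)fg-\int_\Omega(F\Delta B+2\nabla B\cdot\nabla F)\,\theta .
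$$

Apply Hölder's inequality with exponents $(4,4,2)$ on the boundary and $(6,2,3)$ in the interior.

(c) In the variable $y=z-\varphi(x)$, the quantity $(\Lambda f,f)$ is the minimum of

$$
\int_{\mathcal O}|\nabla_xF-\nabla\varphi\,\partial_yF|^2+|\partial_yF|^2+F^2
$$

over extensions $F$ of $f$. Let $\Lambda_\xi$ correspond to $\varphi(\cdot-\xi)$. Since $\nabla\varphi\in C^{3/4}$, the symmetric operator $\Lambda_\xi-\Lambda:H^{1/2}\to H^{-1/2}$ has norm $O(|\xi|^{3/4})$. If $k_\lambda$ is the kernel of $\Delta_\lambda$, then

$$
[\Delta_\lambda,\Lambda]f=\int k_\lambda(\xi)(\Lambda_\xi-\Lambda)f(\cdot-\xi)\,d\xi ,
$$

and (c) follows.

(d) Differentiate $\langle\mathcal Hg,w\rangle=0$, with $w\in H_0^1$ transported by the flow. This gives $\langle\mathcal Kg,w\rangle=-\beta(\mathcal Hg,w)$. Since $\mathcal Kg$ has zero trace, for $F,w$ as in (a) we obtain

$$
\mathcal K^*F=-N\cdot\mathcal B\nabla w|_\Gamma+\mathcal H^*\big(\operatorname{div}(\mathcal B\nabla w)-w\operatorname{div}v\big). \tag{2.5}
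$$

The first claim follows from $\|\mathcal B\nabla w\|_1\lesssim\|\nabla v\|_{L^\infty\cap W^{1,3}}\|F\|_0$. The second follows from (2.4) with $f=\theta=\mathcal Hg$. ∎

## 3. The $H^3$ estimate

Define

$$
h(t)=1+\big|\nabla^3p|_\Gamma\big|_0+\big|\nabla^2D_tp|_\Gamma\big|_0+\big|\nabla D_t^2p|_\Gamma\big|_0 .
$$

**Proposition 4.** There are $T_0$ and $M_1$, depending only on $M_0$, with the following property. Every smooth solution on $[0,T]$, $T\le T_0$, with $\mathcal N_3(0)\le M_0$ and $A(0)\ge1/M_0$ satisfies

$$
\sup_{[0,T]}\mathcal N_3+\int_0^Th^2\,dt\le M_1,\qquad A\ge\frac1{2M_0}.
$$

Assume that $\mathcal N_3\le M$ on $[0,T]$. Constants $C_0$ depend only on $M_0$, while constants $C$ may also depend on $M$. We take $T$ small in terms of $M_0$ and $M$, and prove $\mathcal N_3\le C_0$ and $\int h^2\le C$. The proposition then follows by a continuity argument with $M=2C_0$.

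### Step 1. Lower norms, vorticity and sound

The time derivatives of $\|U\|_2^2$ and $\int|\nabla^2U|^3$ are bounded by $C$. For the second, use $\nabla^2U\in L^4$ and $D_t\nabla^2U\in L^2$. Also

$$
|\partial_t\varphi|_2+|(A,a)|_{3/2}+|\partial_t(A,a)|_{1/2}\le C .
$$

Integration in time and interpolation give

$$
\|U\|_2+\|\nabla^2U\|_{L^3}+|\varphi|_{5/2}+|a|_{5/4}\le C_0,\qquad A\ge\frac1{2M_0},\qquad \|\nabla\varphi-\nabla\varphi(0)\|_{L^\infty}\le CT^{1/2}. \tag{3.1}
$$

In particular $\|\mathcal R_2\|_1+\|\mathcal R_3\|_0\le C_0$.

If $w|_\Gamma=0$, then $D_tw|_\Gamma=0$, and therefore

$$
\frac d{dt}\int\big(\rho_p|D_tw|^2+|\nabla w|^2\big)\le C\int\big(|D_tw|^2+|\nabla w|^2\big)+2\int\Box w\,D_tw . \tag{3.2}
$$

Taking $w=D_t^2p$ gives $\|D_t^2p\|_1+\|D_t^3p\|_0\le C_0$. Now apply (2.3) to the Dirichlet problems

$$
\Delta p=\rho_pD_t^2p+\mathcal R_2,\qquad \Delta D_tp=\rho_pD_t^3p+\mathcal R_3 . \tag{3.3}
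$$

Using also $\operatorname{div}v=-\kappa D_tp$ and the transport equations (2.2), we get

$$
\|p\|_3+\|\operatorname{div}v\|_2+\|\omega\|_2+\|S\|_3\le C_0 . \tag{3.4}
$$

### Step 2. Hidden regularity of the Taylor coefficient

Multiply $\Box w$ by $\partial_zw$ and integrate by parts. For any smooth $w$ this gives

$$
\Big|\int_0^T\!\!\int_{\mathbb T^2}(N\cdot\nabla w)\partial_zw-\tfrac12|\nabla w|^2+\tfrac12\rho_p|D_tw|^2\Big|\le C\,I(w),
$$

where $I(w)=\sup_t\|(D_tw,\nabla w,\Box w)\|_0^2$. The boundary integrand is at least $\frac14|\partial_nw|^2-C_0\sum_i|\tau_i\cdot\nabla w|^2$. Write $[\![f]\!]$ for the norm of $f|_\Gamma$ in $L^2((0,T)\times\mathbb T^2)$. Then

$$
[\![\nabla w]\!]^2\le C_0\sum_i[\![\tau_i\cdot\nabla w]\!]^2+C\,I(w). \tag{3.5}
$$

Let $f_q=D_t^{2-q}p$ for $q=0,1,2$. These functions vanish on $\Gamma$, so (3.5) gives $[\![\nabla f_0]\!]\le C$. Differentiating $f_q|_\Gamma=0$ gives $\nabla^2f_1(\tau_i,\tau_j)=-\varphi_{ij}\partial_zf_1$ and

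$$
\nabla^3p(\tau_i,\tau_j,\tau_l)=A\varphi_{ijl}+\varphi_{ij}\partial_lA+\varphi_{il}\partial_jA+\varphi_{jl}\partial_iA\qquad\text{on }\Gamma . \tag{3.6}
$$

Thus for $q=1,2$ the purely tangential components of $\nabla^{q+1}f_q$ are bounded by $C$ in $L^2(\mathbb T^2)$.

The fields $\tau_i$ are too rough to commute with $\Box$. Given $\varepsilon>0$, mollify $\tau_i(0)$ to obtain smooth fields $\tau_i'(x)$. By (3.1) we can arrange $|\tau_i'-\tau_i|\le\varepsilon$ on $[0,T]$. For $q=1,2$, the functions $w=\nabla^qf_q(\tau'_{i_1},\dots,\tau'_{i_q})$ satisfy $I(w)\le C_\varepsilon$. So (3.5) gives

$$
[\![\nabla^{q+1}f_q(\tau_{i_1},\dots,\tau_{i_q},\cdot)]\!]\le C_0\varepsilon\,[\![\nabla^{q+1}f_q]\!]+C_\varepsilon .
$$

These components, together with $\nabla^{q-1}\Delta f_q$, determine the symmetric tensor $\nabla^{q+1}f_q$. By (3.3), on $\Gamma$ we have $\Delta f_1=\mathcal R_3$ and $\nabla\Delta f_2=\rho_p\nabla f_0+\mathcal R_3$. Both are bounded by $C$ in $[\![\cdot]\!]$, because $\|\mathcal R_3\|_1\le C$. Choose $\varepsilon$ small in terms of $M_0$ and absorb the first term. This proves $\int_0^Th^2\le C$.

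It follows that $|A|_2+|\mathcal DA|_1+|\mathcal D^2A|_0\le Ch$. The functions $V,\nabla V,\mathcal DV$ are bounded, and $\rho|_\Gamma\in H^{5/2}$ is transported by $\mathcal D$. Therefore

$$
|\partial_{t,x}^2A|_0+|\partial_{t,x}^2a|_0\le Ch,\qquad |\partial_{t,x}a|_{1/2}\le C,\qquad |\partial_{t,x}a|_0\le C_0 . \tag{3.7}
$$

The last bound follows by integrating the first in time.

### Step 3. The surface equations

In Steps 3–5 we extend $\tau_i$ into $\Omega_t$ as $(e_i,\sigma_i)$, where $\sigma=\mathcal H\nabla\varphi$. Then

$$
\|\sigma\|_2\le C_0,\qquad \|D_t\sigma\|_2\le C .
$$

The second bound follows from (2.3). Indeed $(1-\Delta)D_t\sigma=-\Delta v\cdot\nabla\sigma-2\nabla v:\nabla^2\sigma$ is bounded in $L^2$, and the trace $\mathcal D\nabla\varphi$ is bounded in $H^{3/2}$.

Fix $i,j,l\in\{1,2\}$ and set

$$
\Phi=\tau_l\cdot\nabla^2v(\tau_i,\tau_j),\qquad W=\nabla^3v(\tau_i,\tau_j,\tau_l),\qquad Q=\nabla^3p(\tau_i,\tau_j,\tau_l).
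$$

Here $W$ is a vector. The scalar $\Phi$ is modelled on the water wave unknown of [ABZ]. Differentiating $\Phi$ gives

$$
W+R=\nabla\Phi+Z,\qquad Z_\alpha=\sum_\gamma\tau_l^\gamma\,\nabla^2(\partial_\gamma v_\alpha-\partial_\alpha v_\gamma)(\tau_i,\tau_j), \tag{3.8}
$$

where $R$ is a sum of products $\tau\tau\,\nabla\sigma\,\nabla^2v$.

We absorb the vorticity and the sound into two corrections. Define $\chi\in H^1(\Omega_t)$ by $\langle\chi,\theta\rangle=\int Z\cdot\nabla\theta$ for all $\theta\in H^1(\Omega_t)$, and put $r=\mathcal H^*(\kappa Q)$. By (3.1), (3.4) and Lemma 3(a),

$$
\|(Q,Z,R)\|_0+\|\chi\|_1+|r|_{1/2}\le C_0 . \tag{3.9}
$$

The surface unknowns are

$$
\psi=\varphi_{ijl}+r,\qquad u=(\Phi+\chi)|_\Gamma .
$$

The quantity $|\psi|_0+|u|_{1/2}$ is at most $C$, and at most $C_0$ at $t=0$. We claim that

$$
\mathcal D\psi=\Lambda u+F_1,\qquad \mathcal Du=-a\psi+F_2+F_3,\qquad |F_1|_0+|F_2|_{1/2}\le C,\qquad |F_3|_{3/4}\le Ch . \tag{3.10}
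$$

*First equation.* The divergence theorem and (3.8) give

$$
N\cdot(W+R)|_\Gamma=\Lambda u+\mathcal H^*\big(\operatorname{div}(W+R)-\Phi\big).
$$

Differentiating $(r,g)=\int\kappa Q\,\mathcal Hg$ in time, with $\mathcal Dg=0$, gives

$$
\mathcal Dr=\mathcal H^*\big(D_t(\kappa Q)+\kappa Q\operatorname{div}v\big)+\mathcal K^*(\kappa Q)-r\operatorname{div}V .
$$

Hence

$$
\begin{aligned}
F_1={}&\big[\mathcal D\varphi_{ijl}-N\cdot(W+R)|_\Gamma\big]+\mathcal K^*(\kappa Q)-r\operatorname{div}V\\
&+\mathcal H^*\big[\operatorname{div}W+D_t(\kappa Q)+\operatorname{div}R-\Phi+\kappa Q\operatorname{div}v\big].
\end{aligned} \tag{3.11}
$$

Differentiate $\partial_t\varphi=N\cdot v|_\Gamma$ three times. This shows that, up to polynomial factors in $\nabla\varphi$, the first bracket consists of the boundary products

$$
\nabla v\,\nabla^3\varphi,\qquad \nabla^2v\,\nabla^2\varphi,\qquad \nabla v\,(\nabla^2\varphi)^2,\qquad \nabla^2v\,\nabla\sigma .
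$$

They are bounded in $L^2$, since $\nabla v$ is bounded and $\nabla^2\varphi$, $\nabla^2v|_\Gamma$, $\nabla\sigma|_\Gamma$ are bounded in $L^4$.

In the second bracket the fourth derivatives cancel, because $\nabla^3\operatorname{div}v+D_t(\kappa\nabla^3p)=\mathcal R_4$. Up to bounded factors, the remaining terms are

$$
\mathcal R_4,\quad D_t\sigma\,\nabla^3p,\quad \nabla\sigma\,\nabla^3v,\quad \nabla^2\sigma\,\nabla^2v,\quad(\nabla\sigma)^2\nabla^2v,\quad\Phi,\quad Q\operatorname{div}v .
$$

Each is bounded in $L^2$ or $L^{3/2}$. Lemma 3(a),(d) now gives $|F_1|_0\le C$.

*Second equation.* By (3.6), it holds with

$$
F_2=\big(D_t\Phi+\rho^{-1}Q+D_t\chi\big)\big|_\Gamma+ar,\qquad F_3=-\rho^{-1}(\varphi_{ij}\partial_lA+\varphi_{il}\partial_jA+\varphi_{jl}\partial_iA). \tag{3.12}
$$

The bound for $F_3$ follows from $H^1\cdot H^1\subset H^{3/4}$. By the momentum equation, $D_t\Phi+\rho^{-1}Q$ is a sum of terms $\tau\tau\tau\,\mathcal R_3$ and $\tau\tau\,D_t\sigma\,\nabla^2v$. These are bounded in $H^1$.

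Similarly, $D_tZ$ is a sum of terms $\tau\tau\tau\,\mathcal R_4$ and $\tau\tau\,D_t\sigma\,\nabla^2\omega$, which are bounded in $L^2$. Differentiating the definition of $\chi$ gives

$$
\langle D_t\chi,\theta\rangle=-\beta(\chi,\theta)+\int\big(D_tZ+Z\operatorname{div}v-Z\cdot\nabla v\big)\cdot\nabla\theta . \tag{3.13}
$$

Thus $\|D_t\chi\|_1\le C$, and (3.10) is proved.

### Step 4. The corrected energy

Put $\psi_\lambda=\Delta_\lambda\psi$, $u_\lambda=\Delta_\lambda u$, $e_\lambda=|\psi_\lambda|_0+|u_\lambda|_{1/2}$ and $\mu=\lambda^{1/2}$. Note that $\mu|u_\lambda|_0\lesssim e_\lambda$.

Let $\tilde a$ be the mollification of $a$ in $x$ at scale $1/\mu$. We use an even, nonnegative Schwartz kernel of integral one with compactly supported Fourier transform. Then $1/C_0\le\tilde a\le C_0$. The Cauchy–Schwarz inequality on the Fourier side gives

$$
\|a-\tilde a\|_{L^\infty}\lesssim|a|_2\Big(\sum_{\xi\in\mathbb Z^2\setminus0}\min(\mu^{-4},|\xi|^{-4})\Big)^{1/2}\le Ch\mu^{-1}. \tag{3.14}
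$$

Expand $\mathcal D$ and $\mathcal D^2$ in terms of $\partial_{t,x}$, which commutes with the mollifier. Bernstein's inequality and (3.7) give

$$
\|\mathcal D^2\tilde a\|_{L^\infty}\le Ch\mu,\qquad \|\mathcal D\tilde a\|_{L^\infty}\le\min(C_0\mu,\,C\mu^{1/2}),\qquad |\mathcal D\tilde a|_{1/2}+\mu^{-1}|\mathcal D\tilde a|_{3/2}\le C . \tag{3.15}
$$

Applying $\Delta_\lambda$ to (3.10), we obtain

$$
\mathcal D\psi_\lambda=\Lambda u_\lambda+[\Delta_\lambda,\Lambda]u+f_\lambda,\qquad \mathcal Du_\lambda=-\tilde a\psi_\lambda+g_\lambda-g_\lambda',
$$

where

$$
\begin{aligned}
f_\lambda&=\Delta_\lambda F_1+[V\cdot\nabla,\Delta_\lambda]\psi,\\
g_\lambda&=\Delta_\lambda(F_2+F_3)+[V\cdot\nabla,\Delta_\lambda]u,\\
g'_\lambda&=\Delta_\lambda(a\psi)-\tilde a\psi_\lambda=[\Delta_\lambda,a]\psi+(a-\tilde a)\psi_\lambda .
\end{aligned}
$$

We use the standard transport commutator estimate

$$
\sum_\lambda\big|[V\cdot\nabla,\Delta_\lambda]f\big|_s^2\lesssim|V|_{5/2}^2|f|_s^2,\qquad s=0,\tfrac12 . \tag{3.16}
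$$

With $\lambda^s|\cdot|_0$ in place of $|\cdot|_s$ on the left, this is [BCD, Lemma 2.100]. At frequencies much larger than $\lambda$ only $V\cdot\nabla\Delta_\lambda f$ contributes, and that part has $H^s$ norm $\lesssim\|\nabla V\|_{L^\infty}|\Delta_\lambda f|_s$. It follows that

$$
\sum_\lambda\big(|f_\lambda|_0^2+|g_\lambda|_{1/2}^2\big)\le Ch^2 .
$$

The function $g'_\lambda$ has frequencies $\lesssim\lambda$. Since $\|a\|_{C^{3/4}}\le Ch$, estimate (3.14) gives

$$
|g'_\lambda|_{1/2}\le Ch(\lambda^{-1/4}+e_\lambda).
$$

Now define

$$
b=\tilde a^{1/4},\qquad \gamma=b^{-3}\mathcal Db,\qquad Y=u_\lambda/b,\qquad X=b\psi_\lambda+\gamma Y,\qquad E_\lambda=|X|_0^2+(\Lambda Y,Y).
$$

We have $|b^{\pm1}|_{5/4}\le C_0$ and $|\gamma Y|_0\le C_0|u_\lambda|_{1/2}$. Hence $e_\lambda^2/C_0\le E_\lambda\le C_0e_\lambda^2$.

In computing $\mathcal DX$, the two terms containing $(\mathcal Db)\psi_\lambda$ cancel. The result is

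$$
\begin{aligned}
\mathcal DY&=-b^2X+b^{-1}(g_\lambda-g_\lambda'),\\
\mathcal DX&=b\Lambda(bY)+(\mathcal D\gamma-b^2\gamma^2)Y+b[\Delta_\lambda,\Lambda]u+bf_\lambda+\gamma b^{-1}(g_\lambda-g'_\lambda).
\end{aligned}
$$

By Lemma 3(d), $\frac12E_\lambda'=(\mathcal DX,X)+(\Lambda Y,\mathcal DY)+O(Ce_\lambda^2)$. We estimate the terms in turn.

- The principal terms add up to $([\Lambda,b]Y,bX)$, which is at most $Ce_\lambda^2$ by Lemma 3(b).
- By (3.15), $\|\mathcal D\gamma-b^2\gamma^2\|_{L^\infty}\le Ch\mu$. This term therefore contributes at most $Che_\lambda^2$.
- By (3.15), $|bX|_{1/2}\le C\mu e_\lambda$. By Lemma 3(c), the term $[\Delta_\lambda,\Lambda]u$ contributes at most $C\lambda^{-1/4}e_\lambda$.
- Since $\|\gamma\|_{L^4}\le C$ and $H^{1/2}\subset L^4$, the other terms contribute at most $Ce_\lambda(|f_\lambda|_0+|g_\lambda|_{1/2}+|g'_\lambda|_{1/2})$.

Altogether,

$$
E_\lambda'\le Ch\big(e_\lambda^2+\lambda^{-1/2}\big)+Ce_\lambda\big(|f_\lambda|_0+|g_\lambda|_{1/2}\big). \tag{3.17}
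$$

The sum of the right side over $\lambda$ is at most $Ch$, and $\int_0^Th\le CT^{1/2}$. Therefore $|\psi|_0+|u|_{1/2}\le C_0$.

### Step 5. Recovering the surface and the velocity

By (3.9), we now have $|\varphi|_3+\big|\Phi|_\Gamma\big|_{1/2}\le C_0$. Write

$$
W=\sum_\alpha\partial_\alpha\big(\tau_l^\alpha\,\nabla^2v(\tau_i,\tau_j)\big)+O(|\nabla\sigma||\nabla^2v|).
$$

Thus $\operatorname{div}W$ is a sum of first derivatives of terms $\tau\tau\tau\,\nabla^2\operatorname{div}v$ and $\tau\tau\,\nabla\sigma\,\nabla^2v$. In particular $\|\operatorname{div}W\|_{-1}\le C_0$. Since $\Delta\Phi=\operatorname{div}(W+R-Z)$, estimate (2.3) gives $\|\Phi\|_1\le C_0$. Then (3.8) gives $\|W\|_0\le C_0$.

At each point, the gradient of a vector field is determined linearly by its divergence, its curl and its derivatives along $\tau_1,\tau_2$. Applying this three times gives

$$
|\nabla^3v|\le C_0\Big(\sum_{i,j,l}|W|+|\nabla^2\operatorname{div}v|+|\nabla^2\omega|\Big).
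$$

Together with (3.4), this gives $\mathcal N_3\le C_0$ and proves Proposition 4. ∎

## 4. Higher regularity

**Proposition 5.** In Proposition 4, for each integer $k\ge4$, $\sup_{[0,T]}\mathcal N_k$ is bounded in terms of $k$, $M_0$ and $\mathcal N_k(0)$.

*Proof.* We use energies of Christodoulou–Lindblad type [CL] and argue by induction, so $C$ may depend on $\sup\mathcal N_{k-1}$. In this proof $\tau_i=(e_i,\varphi_i)$ is extended independently of $z$.

Put $L=h\log(e+\mathcal N_k)$. The Brezis–Gallouet inequality $\|f\|_{L^\infty}\lesssim(1+|f|_1)\log(e+|f|_{3/2})$ gives

$$
\|\nabla^2\varphi\|_{L^\infty}+\|D_t\tau_i\|_{L^\infty}+\|\mathcal DA\|_{L^\infty}\le CL .
$$

For $0\le j\le k$, let

$$
(Q,W)=\big(\nabla^jD_t^{k-j}(p,v)\big)(\tau_{i_1},\dots,\tau_{i_j}).
$$

Let $\psi=\varphi_{i_1\dots i_k}$ if $j=k$, and $\psi=0$ otherwise. By (2.1), both $\rho D_tW+\nabla Q$ and $\kappa D_tQ+\operatorname{div}W$ are bounded in $L^2$ by $CL\mathcal N_k$. Thus

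$$
\frac12\frac d{dt}\int\big(\rho|W|^2+\kappa Q^2\big)=-(Q,N\cdot W)+O(CL\mathcal N_k^2). \tag{4.1}
$$

For $j=0$ the boundary term vanishes. For $j\ge1$ we claim that, on $\Gamma$,

$$
|Q-A\psi|_{1/2}\le CL\mathcal N_k,\qquad |N\cdot W|_{-1/2}\le C\mathcal N_k,\qquad |N\cdot W-\mathcal D\psi|_0\le CL\mathcal N_k\ \text{ if }j=k. \tag{4.2}
$$

Apply the chain rule to $\partial_{i_1}\cdots\partial_{i_j}\big(D_t^{k-j}(p,v)|_\Gamma\big)$. This produces $(Q,W)$, the term $\psi\,\partial_z(p,v)$, and remainders. Up to polynomial factors in $\nabla\varphi$, each remainder has the form $\mathcal P_m|_\Gamma\,\Pi$ with $2\le m\le k-1$. Here $\Pi$ is a product of at most $m$ factors $\partial^\alpha\varphi$, with $|\alpha|\ge2$ and $\sum(|\alpha|-1)=k-m$. There are three cases.

- If $m=k-1$, then $|\mathcal P_m|_{1/2}\le C\mathcal N_k$ and $\|\Pi\|_{H^1\cap L^\infty}\le CL$.
- If $3\le m\le k-2$, then $|\mathcal P_m|_{1/2}\le C$ and $|\Pi|_2\le C\mathcal N_k$.
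- If $m=2$, then $|\mathcal P_2|_{1/2}\le C$ and $|\Pi|_1\le C\mathcal N_k$. For the pressure, $\mathcal P_2$ is $\nabla^2p$ or $\nabla D_tp$, so in addition $|\mathcal P_2|_1\le Ch$.

So the pressure remainders are bounded by $CL\mathcal N_k$ in $H^{1/2}$, and the velocity remainders by $CL\mathcal N_k$ in $L^2$. Since $D_t^{k-j}p|_\Gamma=0$, the first claim follows.

For the second claim, $W|_\Gamma$ is the $x$-derivative of a term $\tau\cdots\tau\,\mathcal P_{k-1}|_\Gamma\in H^{1/2}$, up to an error $O(|\nabla^2\varphi||\mathcal P_{k-1}|)\in L^2$.

For the third, differentiate $\partial_t\varphi=N\cdot v|_\Gamma$ a total of $k$ times. The Moser product inequality gives

$$
\big|\mathcal D\psi-N\cdot\partial_{i_1}\cdots\partial_{i_k}(v|_\Gamma)\big|_0\lesssim\|\nabla V\|_{L^\infty}|\varphi|_k+\|\nabla^2\varphi\|_{L^\infty}|V|_{k-1}\le CL\mathcal N_k .
$$

Together with the bound on the velocity remainders, this proves (4.2).

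Let $\mathcal E$ be the sum of all the quantities $\int(\rho|W|^2+\kappa Q^2)+(A\psi,\psi)$, plus $e+\|\nabla^{k-1}\omega\|_0^2+\|\nabla^kS\|_0^2$. By (2.2), (4.1) and (4.2), we have $\mathcal E'\le CL\mathcal N_k^2$.

The equations express the derivative of $(p,v)$ along $N$ through $\omega$ and the derivatives $D_t$, $\tau_i\cdot\nabla$ of $(p,v)$. Induction on the number of normal directions gives, pointwise,

$$
|\nabla^k(p,v)|\le C\Big(\sum|(Q,W)|+|\nabla^{k-1}\omega|+\sum|\mathcal R_k|\Big).
$$

Since $\|\mathcal R_k\|_0\le C$, we get $\mathcal N_k^2\le C\mathcal E$. Hence $\mathcal E'\le Ch\,\mathcal E\log\mathcal E$, and $\mathcal E$ stays bounded because $h$ is integrable. ∎

## 5. Smooth solutions and smooth data

The next statement is essentially known from [Li, Tr]. We include a proof because we need $H^\infty$ solutions with variable entropy.

**Proposition 6.** Smooth data that are compatible to all orders and satisfy $A>0$ have a smooth solution on some time interval.

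*Proof.* Use Lagrangian coordinates $\eta(t):\mathcal O\to\Omega_t$ with $\eta(0)=\Theta$, and put $J=\det\nabla\eta$. The problem becomes

$$
\mathcal F(\eta,p):=\Big(\rho(p,S_0)\eta_{tt}+(\nabla\eta)^{-T}\nabla p,\ \ J-\frac{J_0\rho_0}{\rho(p,S_0)}\Big)=0,\qquad p|_{y=0}=0 .
$$

By compatibility and Borel's lemma, there is a smooth pair $(\eta^a,p^a)$ with the given data and $p^a|_{y=0}=0$, such that $f^a=\mathcal F(\eta^a,p^a)$ vanishes to infinite order at $t=0$. On a short interval $[0,T_1]$, both $J$ and $-\partial_yp^a|_{y=0}$ have positive lower bounds.

Consider perturbations of $(\eta^a,p^a)$ in $H^\infty((-\infty,T_1)\times\mathcal O)$ that vanish for $t<0$ and whose pressure vanishes at $y=0$. Extend the values of $\mathcal F$ by zero to $t<0$. Then $\mathcal F$ is a smooth tame map between tame Fréchet spaces.

By the Nash–Moser theorem [Ha, II.3.1.1 and III.1.1.1], such a map is locally invertible if its derivatives on a neighbourhood have a continuous tame family of inverses. Granting this, the range of $\mathcal F$ contains $f^a(\cdot-\varepsilon)$ for small $\varepsilon>0$. This gives a solution on $[0,\varepsilon]$.

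*The linear problem.* For a variation $(\xi,\pi)$, put $X=J(\nabla\eta)^{-1}\xi$ and $q=\pi-J^{-1}X\cdot\nabla p$. By the Piola identity, the linearized equations take the form

$$
\mathsf MX_{tt}+\nabla q=\ell_1(X,X_t,q)+f,\qquad \mathsf kq+\operatorname{div}X=\ell_2(X)+g,\qquad q=\mathsf aX_3\ \text{ at }y=0 . \tag{5.1}
$$

Here $\mathsf M=\rho J^{-1}\nabla\eta^T\nabla\eta$, $\mathsf k=J_0\rho_0\rho_p/\rho^2$ and $\mathsf a=-\partial_yp/J$ are uniformly positive, and $\ell_1,\ell_2$ are multiplication operators.

*Existence.* Use Galerkin spaces of smooth vector fields that are invariant under $\partial_x$ and whose union is dense in $H^1(\mathcal O)$. Define $q$ by the second equation in (5.1), and require for all test fields $Y$ that

$$
\int_{\mathcal O}\big((\mathsf MX_{tt}-\ell_1-f)\cdot Y-q\operatorname{div}Y\big)+\int_{y=0}\mathsf aX_3Y_3=0 .
$$

Apply $\partial^\alpha=\partial_{t,x}^\alpha$ and test with $\partial^\alpha X_t$. The leading terms are half the time derivative of

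$$
\int_{\mathcal O}\big(\mathsf M\partial^\alpha X_t\cdot\partial^\alpha X_t+\mathsf k|\partial^\alpha q|^2\big)+\int_{y=0}\mathsf a|\partial^\alpha X_3|^2 . \tag{5.2}
$$

Integrate the boundary term $[\partial^\alpha,\mathsf a]X_3\,\partial_t\partial^\alpha X_3$ by parts in $t$, and bound the commutator at the endpoint by the integral of its time derivative. Every error then contains at most $|\alpha|$ derivatives $\partial_{t,x}$ of $X$, $X_t$, $q$ or $X_3|_{y=0}$.

Gronwall's inequality bounds all these derivatives. In the limit we get a solution of (5.1) with all $(t,x)$-derivatives in $L^2$. The equations give $\partial_yq$ and $\partial_yX_3$. The first two momentum equations form a linear ODE in $t$ for $(X_1,X_2)$, which therefore has the $y$-regularity of $(X_3,q)$. Iterating shows that the solution is smooth. The estimate with $\alpha=0$ gives uniqueness.

*Tame estimate.* Let $n_s(t)$ be the sum of the space-time $H^s$ norms of $(X,X_t,q)$ and $X_3|_{y=0}$ up to time $t$. Then $n_0\lesssim\|(f,g)\|_{H^1}$. Let $B_s\ge1$ bound the coefficients in $C^{s+2}$, and put

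$$
\varrho_s=\|(f,g)\|_{H^{s+1}}+B_s\|(f,g)\|_{H^1}.
$$

We work on a neighbourhood where $B_1$ is bounded. The standard interpolation estimates for commutators bound (5.2) by $C_s(n_s(t)^2+\varrho_s^2)$ for $|\alpha|\le s$.

The quantity $\varpi=\operatorname{curl}(\mathsf MX_t)$ satisfies $\partial_t\varpi=\operatorname{curl}(\mathsf M_tX_t+\ell_1+f)$. Since $\mathsf M>0$, equations (5.1) express $\partial_y(X_t,q)$ linearly through $\partial_{t,x}(X_t,q)$ and $\varpi,X,X_t,q,f,g_t$. Induction on the number of $y$-derivatives gives

$$
n_s(t)^2\le C_s\Big(\int_0^tn_s^2\,dt'+n_{s-1}(t)^2+\varrho_s^2\Big).
$$

By Gronwall's inequality and induction on $s$, we get $n_s\le C_s\varrho_s$. This is the tame estimate. Applying it to the difference of two solutions gives continuity of the family of inverses. ∎

**Lemma 7.** For $k\ge3$, compatible $H^k$ data are limits of smooth data that are compatible to all orders. The convergence is that of $(U\circ\Theta,\varphi)$ in $H^k\times H^k$.

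*Proof.* We have

$$
D_t^{2i}p=\rho_p^{-i}\Delta^ip+\mathcal R_{2i},\qquad D_t^{2i+1}p=-\kappa^{-1}\rho_p^{-i}\Delta^i\operatorname{div}v+\mathcal R_{2i+1}.
$$

Suppose that $\partial_y^iw|_{y=0}=0$ for $i<j$. Add $w$ to $p\circ\Theta$ if $j$ is even, and to $v_3\circ\Theta$ if $j$ is odd. This preserves the conditions of order less than $j$. It changes $D_t^jp|_\Gamma$ by $c_j\,\partial_y^jw|_{y=0}$, where $c_0=1$ and each $c_j$ is a nonvanishing smooth function of the traces of $U$ and $\nabla\Theta$.

Start with any smooth approximating sequence. For $j=0,\dots,k-1$ in turn, the error $D_t^jp|_\Gamma$ is smooth and tends to zero in $H^{k-j-1/2}$. Remove it as above, using a standard trace lifting. The correction is smooth and tends to zero in $H^k$.

For $j\ge k$, use corrections $y^j\zeta(y/\varepsilon_j)g_j(x)$, where $\zeta$ is a cutoff equal to one near $0$. Their $H^j$ norms are $O(\varepsilon_j^{1/2})$. If the $\varepsilon_j$ are chosen successively small enough, the sum converges in $H^\infty$ and is arbitrarily small in $H^k$. ∎

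## 6. Comparing two solutions

As in [IPTT], we compare solutions on the intersection of their domains. Let $(U,\varphi)$ and $(U',\varphi')$ be solutions bounded in $H^3$. Assume, for the first solution only, that $A$ has a positive lower bound and $A\in H^2_{t,x}$. Put $\dot U=U-U'$, $d=\varphi-\varphi'$ and $\varphi_*=\min(\varphi,\varphi')$, and define

$$
\mathsf D(t)=\int_{z<\varphi_*}\big(\rho|\dot v|^2+\kappa\dot p^2+\dot S^2\big)+\int_{\mathbb T^2}Ad^2 .
$$

**Lemma 8.** We have

$$
\mathsf D'\le C(1+|\mathcal DA|_1)\,\mathsf D\,\log^{1/2}(e^2+1/\mathsf D).
$$

Let $c$ be large in terms of the bounds on the solutions. Then the same inequality holds with the integrals restricted to $|x|<r_0-ct$ and $z>-r_0+ct$, as long as $ct\le r_0/4$ and $|\varphi_*|\le r_0/2$ there. In that case the solutions need only be defined locally.

*Proof.* The interior density $\mathsf e$ of $\mathsf D$ satisfies $\partial_t\mathsf e+\operatorname{div}(\mathsf ev+2\dot p\dot v)=O(|\dot U|^2)$. Let $N_*=(-\nabla\varphi_*,1)$. On $z=\varphi_*$ we have, almost everywhere,

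$$
\begin{aligned}
v\cdot N_*-\partial_t\varphi_*&=O(|\dot v|),\\
\dot p&=Ad+O\big(|d|^{3/2}+|d||\partial_z\dot p|\big),\\
\mathcal Dd&=\dot v\cdot N_*+O\big(|d|+|\dot v||\nabla d|\big).
\end{aligned}
$$

The first relation follows from the two kinematic conditions. The second is Taylor's formula, using $\nabla p,\nabla p'\in C^{1/2}$ and the vanishing of each pressure on its own surface. The third follows from $\mathcal Dd=(v|_\Gamma-v'|_{\Gamma'})\cdot N'$.

The leading boundary terms in $\mathsf D'$ therefore cancel, and

$$
\mathsf D'\le C\mathsf D+\int|\mathcal DA|\,d^2+C\int_{z=\varphi_*}\Big(|\dot U|^3+|d||\dot v|\big(|\nabla d|+|d|^{1/2}+|\partial_z\dot p|\big)\Big).
$$

The intersection is a Lipschitz domain, so its $H^1$ functions have traces in $L^4$. Interpolation between $L^2$ and $H^3$ gives, on $z=\varphi_*$,

$$
\|\dot U\|_{L^4}\le C\mathsf D^{1/3},\qquad \|\partial_z\dot p\|_{L^4}+\|\nabla d\|_{L^4}+\big\||d|^{1/2}\big\|_{L^4}\le C\mathsf D^{1/6}.
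$$

Since $|d|_0\le C\mathsf D^{1/2}$, the last integral is at most $C\mathsf D$.

For the remaining term we follow Yudovich [Yu]. For $q\ge2$ we have $\|f\|_{L^q}\lesssim\sqrt q\,|f|_1$, and $d$ is bounded. Hence

$$
\int|\mathcal DA|\,d^2\le C\sqrt q\,|\mathcal DA|_1\,\mathsf D^{1-1/q}.
$$

Take $q=\log(e^2+1/\mathsf D)$.

In the local version the domains are uniformly Lipschitz. The additional lateral and bottom fluxes are nonpositive when $c$ is large. ∎

By Osgood's lemma, $\mathsf D(0)=0$ implies $\mathsf D\equiv0$. Under uniform bounds, $\sup_t\mathsf D\to0$ as $\mathsf D(0)\to0$.

## 7. Proof of Theorem 1

Consider any sequence of smooth data, compatible to all orders, that converges in $H^3$ to the given data. Such sequences exist by Lemma 7. We apply Proposition 4 with $2M_0$ in place of $M_0$.

The corresponding smooth solutions exist on a common interval $[0,T]$. Indeed, if one stopped earlier, Propositions 4 and 5 would give it a smooth limit at that time, compatible to all orders and with $A>0$. Proposition 6 would then continue it.

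For states bounded in $H^3$, $\mathsf D$ tends to zero exactly when the $L^2$ distance between the pairs $(U\circ\Theta,\varphi)$ does. To see this, take extensions of $U,U'$ bounded in $H^3$, and note that $\|\Theta-\Theta'\|_{L^2}$ and $|\Omega\triangle\Omega'|$ are $O(|d|_0)$. By Lemma 8 and interpolation, $(U^n\circ\Theta^n,\varphi^n)$ therefore converges in $C([0,T];H^s\times H^s)$ for every $s<3$.

The limit is a classical solution. It inherits the lower bound on $A$ and the $H^2_{t,x}$ bound from (3.7). Lemma 8 gives assertion 2. If the data are approximated in $H^k$, Proposition 5 gives assertion 4. Strong convergence in $H^3$ follows from the next claim.

**Claim.** After reducing $T$ in terms of $M_0$, the family $\{(U^n\circ\Theta^n,\varphi^n)(t)\}_{n,t}$ is precompact in $H^3\times H^3$.

*Proof.* Pull all interior quantities back to $\mathcal O$. For a bounded family $f$ in a normed space, let $\alpha(f)$ be the infimum of the radii for which finitely many balls cover it. Let $\delta$ be this number for the family in the claim. We show that $\delta\le CT^{1/4}\delta$.

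The quantity $\alpha$ is subadditive and is unchanged by taking closed convex hulls. Also

$$
\alpha(\{T_\iota f_\iota\})\le\sup_\iota\|T_\iota\|\ \alpha(\{f_\iota\}) \tag{7.1}
$$

provided $\{T_\iota f\}$ is precompact for each $f$ in a dense set. This holds in particular if $\{T_\iota\}$ is precompact in operator norm.

Our family is already precompact in $H^s\times H^s$ for $11/4<s<3$. The pulled-back derivatives $H^j\to H^{j-1}$, $j\le3$, depend continuously on the state in this topology, in operator norm. Hence so do the elliptic solution operators in (2.3) and (3.13), the operators $\mathcal H$ and $\mathcal H^*$, and, by (2.5), $\mathcal K^*$.

It follows that these families are precompact:

- $\nabla U$ in $L^\infty\cap W^{1,4}$, and $\mathcal R_3$ in $L^2$;
- $\sigma$ in $H^2$, $\nabla^2\varphi$ in $L^4$, and $a$ in $H^{5/4}$;
- $D_t\sigma$ in $H^1$, by its elliptic equation, and hence in $H^{7/4}$ by interpolation.

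In particular $\alpha_{L^2}(\mathcal R_4)\le C\delta$.

*Interior quantities.* Consider the propagators of the Dirichlet problem for $\Box$, acting on $(w,D_tw)\in H_0^1\times L^2$. They are uniformly bounded by (3.2). For data in $C_c^\infty(\mathcal O)$, apply (3.2) also to $D_tw$, and use (2.3) together with

$$
\|[\Box,D_t]w\|_0\le C(\|w\|_2+\|D_t^2w\|_0).
$$

This bounds the solutions uniformly in $H^2\times H^1$. Their supports are uniformly bounded, by finite propagation speed. So (7.1) applies to these propagators. It also applies to the transport propagators on $L^2$, which preserve $H^1$ bounds and bounded supports.

The initial data form a precompact family, and the sources are of type $\mathcal R_4$. Duhamel's formula and (3.3) give

$$
\alpha_{H^3}(p,S)+\alpha_{H^2}(\operatorname{div}v,\omega)\le CT\delta,\qquad\text{and hence}\qquad \alpha_{L^2}(Z)+\alpha_{H^1}(\chi)+\alpha_{H^{1/2}}(r)\le CT\delta . \tag{7.2}
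$$

*Surface quantities.* In each product in (3.11)–(3.13), all factors but at most one belong to the precompact families above. The remaining factor has $\alpha\le C\delta$. Thus

$$
\alpha_{L^2}(\psi,F_1)+\alpha_{H^{1/2}}(u,F_2)\le C\delta .
$$

The family $F_3/h$ is bounded in $H^{3/4}$, so it is precompact in $H^{1/2}$.

Write $\operatorname{tail}(c_\lambda)=\lim_{\lambda_0\to\infty}\sup_{n,t}\sum_{\lambda>\lambda_0}c_\lambda^2$. For bounded families on the torus, $\operatorname{tail}(|\Delta_\lambda f|_s)\approx\alpha_{H^s}(f)^2$. For a fixed trigonometric polynomial $f$, the commutators in (3.16) have zero tail. Approximating $\psi$ and $u$ by finitely many such polynomials, we obtain

$$
\operatorname{tail}(e_\lambda)+\operatorname{tail}(|f_\lambda|_0)+\operatorname{tail}(|g_\lambda|_{1/2}/h)\le C\delta^2 .
$$

Now sum (3.17) over $\lambda>\lambda_0$ and integrate in time. The initial tail is zero, so $\operatorname{tail}(e_\lambda)\le CT^{1/2}\delta^2$. Equivalently,

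$$
\alpha_{L^2}(\psi)+\alpha_{H^{1/2}}(u)\le CT^{1/4}\delta . \tag{7.3}
$$

*Conclusion.* Step 5 recovers $\nabla^3\varphi$ and $\nabla^3v$ from the quantities in (7.2) and (7.3), through operator families to which (7.1) applies. The extra terms are $\Phi$ and products $\tau\tau\,\nabla\sigma\,\nabla^2v$, which are precompact in $L^2$. Hence $\delta\le CT^{1/4}\delta$, and $\delta=0$ for small $T$. ∎

By the claim, the smooth solutions converge in $C([0,T];H^3\times H^3)$. This proves assertion 1.

For assertion 3, take a convergent sequence of $H^3$ data. Approximate the $n$th solution within $1/n$ in $C([0,T];H^3\times H^3)$ by a smooth solution, and apply the convergence just proved to these smooth solutions. ∎

## 8. Proof of Theorem 2

Passing to the freely falling frame, that is, translating space by $Gt^2/2$ and subtracting $Gt$ from $v$, reduces the problem to $G=0$. Shrink $r$ so that the boundary graphs have small slope.

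*Local solutions.* Fix a boundary point and take it as the origin. Cut off the graph function and regard it as a function on $\mathbb T^2$. Let $\zeta$ be a cutoff with small support, with $0\le\zeta\le1$ and $\zeta=1$ near the origin. In flattened coordinates, replace the data by

$$
\zeta\,U_0\circ\Theta+(1-\zeta)(-ye^y,0,0).
$$

The new pressure vanishes at $y=0$. Its derivative $-\partial_yp$ there is a convex combination of positive functions, so the Taylor sign condition holds.

The compatibility errors of orders $1,\dots,k-1$ vanish near $x=0$. Remove them successively as in Lemma 7. At each step, multiply the lifting by a cutoff in $x$ that equals one on the support of the error and vanishes near $0$. These corrections do not change $\partial_yp$ at $y=0$.

We obtain data for Theorem 1 that agree with the original data on a ball. The radius of the ball and the bounds on the new data depend only on $k,r,K$. Theorem 1 and Proposition 5 give a solution with uniform $H^k$ bounds. Near interior points, cut off the data and use the $H^k$ theory of symmetric hyperbolic systems [Ka].

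*Patching and uniqueness.* Where two boundary patches overlap, the slopes are small, so for a short time both surfaces are $H^k$ graphs in the same direction. By the local form of Lemma 8, and the classical domain of dependence property in the interior, the local solutions agree on the overlaps of smaller balls for a uniform time. They therefore define a solution of (1.1).

This solution locally satisfies the hypotheses on the first solution in Lemma 8. So any other uniformly $H^3$ solution that agrees with it at some time agrees with it for a further time of fixed length. This proves uniqueness on $[0,T]$.

*Continuity.* A bounded domain needs only finitely many patches. Along a sequence of data converging in $H^3$, we can use the same charts, cutoffs and liftings, and the extended data then converge in $H^3$. Continuity in time and continuous dependence follow from Theorem 1 and [Ka]. ∎
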